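\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\Heis}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Almost polynomial bounds for the Gowers--Long conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Green proved, by an ineffective argument, that rounded multiplication on a
$\delta$-net in $\SO(3)$ agrees with a group operation on only a proportion
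$o(1)$ of pairs. We show that this proportion is at most
$\delta^{c/\log\log(1/\delta)}$. The same bound holds in every connected Lie
group that is not nilpotent. In every nonabelian connected Lie group we obtain
the bound $\exp(-c\sqrt{\log(1/\delta)})$, and we show that this is sharp for
the Heisenberg group. We also answer Green's question on approximate
homomorphisms to the Heisenberg group.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a maximal $\delta$-separated subset of $\SO(3)$ in the Frobenius
metric, so that $|X|\asymp\delta^{-3}$. For $x,y\in X$ let $x\circ y$ be a point
of $X$ nearest to $xy$. Gowers and Long \cite{GL} introduced this example in
their study of partially associative operations. They conjectured that no
positive proportion of its multiplication table embeds in a group.

\subsection*{Previous results}
Green \cite[Theorem 1.1]{Green} proved the conjecture: for any injection $\iota$
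of $X$ into a group, at most $\varepsilon(\delta)|X|^2$ pairs satisfy
$\iota(x)\iota(y)=\iota(x\circ y)$, where $\varepsilon(\delta)\to0$ as
$\delta\to0$. His proof uses the Breuillard--Green--Tao structure theorem
\cite{BGT} and gives no rate of decay. He remarked that it could probably be
adapted to simple Lie groups, and he left open a related question about the
Heisenberg group. Qualitative structure theorems for metric approximate groups
have since been proved \cite{HR,RW}. To my knowledge, however, Green's theorem
is the best previous result on this problem, and no explicit rate was known.

\subsection*{New results}

\begin{theorem}\label{thm:so3}
There are effective absolute constants $c,\delta_0>0$ with the following
property. Let $0<\delta<\delta_0$, let $(X,\circ)$ be as above, and let
$\iota_1,\iota_2,\iota_3$ be injections of $X$ into a group. Then
\[
 \#\{(x,y)\in X^2:\iota_1(x)\iota_2(y)=\iota_3(x\circ y)\}
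 \le \delta^{\,c/\log\log(1/\delta)}\,|X|^2 .
\]
\end{theorem}

One can always make one pair agree, which is a proportion $\asymp\delta^6$.
Thus Theorem~\ref{thm:so3} determines the logarithm of the largest possible
proportion up to a factor $O(\log\log(1/\delta))$. I do not know whether this
factor can be removed.

More generally, let $L$ be a connected Lie group of dimension $D$, with a
left-invariant Riemannian metric $\dist$. Fix a compact set $\Omega\subset L$
and $\lambda\ge1$. Let $R(\delta)$ be the largest possible number of triples
$(x_1,x_2,x_3)\in X_1\times X_2\times X_3$ with
\begin{equation}\label{eq:triple}
 \dist(x_1x_2,x_3)\le\lambda\delta,\qquad
 \iota_1(x_1)\iota_2(x_2)=\iota_3(x_3),
\end{equation}
where $X_1,X_2,X_3\subset\Omega$ are $\delta$-separated, $G$ is any group, and
the maps $\iota_i:X_i\to G$ are injective. Trivially
$R(\delta)\ll\delta^{-2D}$. If $L$ is abelian and $\Omega$ is a neighbourhood
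of the identity, a piece of a lattice attains this order.

\begin{theorem}\label{thm:main}
There is $c=c(L,\Omega,\lambda)>0$ such that the following hold for all
sufficiently small $\delta$.
\begin{enumerate}
\item[(a)] If $L$ is not nilpotent, then
$R(\delta)\le\delta^{\,c/\log\log(1/\delta)}\,\delta^{-2D}$.
\item[(b)] If $L$ is not abelian, then
$R(\delta)\le\exp\bigl(-c\sqrt{\log(1/\delta)}\bigr)\,\delta^{-2D}$.
\end{enumerate}
\end{theorem}

Part (a) covers all compact connected nonabelian Lie groups. Part (b) is sharp
up to the value of $c$, so the hypothesis in (a) cannot be weakened to
``not abelian''. Let $\Heis$ be $\R^3$ with the law
$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$.

\begin{theorem}\label{thm:sharp}
There is $C>0$ such that for every sufficiently small $\delta$ there are a
maximal $\delta$-separated subset $X$ of $[0,1]^2\times[0,10]\subset\Heis$ and
an injection $\iota$ of $X$ into a group for which at least
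$\exp(-C\sqrt{\log(1/\delta)})\,\delta^{-6}$ triples in $X^3$ satisfy
$\dist(x_1x_2,x_3)<\delta/2$ and $\iota(x_1)\iota(x_2)=\iota(x_3)$.
\end{theorem}

A \emph{$K$-approximate group} is a symmetric set $A\ni1$ such that $A^2$ is
covered by $K$ left translates of $A$. Green \cite[Question 1]{Green} asked
whether $|A|/N^3\to\infty$, for fixed $K$, in the following situation.

\begin{corollary}\label{cor:green}
Let $A$ be a finite $K$-approximate group, let $N$ be an integer larger than an
absolute constant, and let $\psi:A^{12}\to\Heis$. Suppose that
\begin{enumerate}
\item[(i)] $\psi(A)\subset[-10,10]^3$;
\item[(ii)] for all $x,y\in N^{-1}\Z\cap[-1,1]$ there is $z$ with
$(x,y,z)\in\psi(A)$;
\item[(iii)] $\psi(h)^{-1}\psi(g)^{-1}\psi(gh)\in\{(0,0,z):|z|\le10/N\}$
whenever $g,h,gh\in A^{12}$.
\end{enumerate}
Then $|A|\ge K^{-9}N^3\exp(c\sqrt{\log N})$, with $c>0$ absolute.
\end{corollary}

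Green writes the domain of $\psi$ as $A$, but the cocycle in (iii) needs values
of $\psi$ on products. We read his question with the domain $A^{12}$ that he
uses in \cite[Propositions 3.1 and 3.2]{Green}.

\subsection*{Method}
Following Green, we apply Tao's noncommutative Balog--Szemer\'edi--Gowers
theorem to a graph, and obtain an approximate group $H\subset G\times L$ with
parameter $K^{O(1)}$, where $1/K$ is the proportion of agreement. After this
the argument is different, and uses no structure theory.

We study the number $T(n,r)$ of translates of $H$ needed to cover the $n$th
powers of elements whose $L$-coordinate is within $r$ of the identity. On these
elements the $n$th power map is a homomorphism up to $K^{O(1)}$ errors,
\emph{uniformly in $n$} (Section~\ref{sec:power}). This has three consequences.
First, $T$ is submultiplicative in $n$. Second, $T(n,r)$ must be very large
once $n$ exceeds a fixed power of $K$. Doubling $n$ repeatedly, as in Bukh's
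work on sums of dilates \cite{Bukh}, then proves (b) in $O(\log K)$ steps.
Third, if $L$ is not nilpotent, the losses accumulated in $T$ can be erased by
shrinking $r$. This lets us square $n$ at each step, and proves (a) in
$O(\log\log K)$ steps.

\section{Reduction to an approximate group}\label{sec:model}

\subsection*{Conventions}
In Sections \ref{sec:model}--\ref{sec:proof} we fix $L,\Omega,\lambda$ and take
$\delta$ small. We may assume $R(\delta)>0$. Choose $G,X_i,\iota_i$ attaining
$R(\delta)$, with $G$ countable, and put
\[
 K=\max\bigl(16,\ \delta^{-2D}/R(\delta)\bigr).
\]
Our task is to bound $K$ from below.

Constants $c,C$, and those implied by $O(\cdot)$ and $\ll$, depend only on
$L,\Omega,\lambda$. We write $x\lesssim y$ for $x\le K^Cy$, and \emph{few}
means $\lesssim1$. In statements with parameters $j,k$ the constants may also
depend on $j,k$; these are used only with $j,k=O(1)$. \emph{No constant depends
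on the exponents $m,n$ or on the radii below.}

Let $\fg$ be the Lie algebra of $L$, with its Euclidean norm, let $\mu$ be left
Haar measure, and let $B(x,r)$ be the open ball in $L$. On a fixed compact set,
multiplication and inversion are Lipschitz and the modular function is bounded.
Near $0$ the exponential map is bi-Lipschitz, and
\begin{equation}\label{eq:bch}
 \log(\exp v_1\cdots\exp v_k)=v_1+\dots+v_k+O\bigl(\max_i|v_i|^2\bigr).
\end{equation}
The left side lies in any subalgebra containing all the $v_i$.

Put $\GG=G\times L$, with $G$ discrete, and let $\pi:\GG\to G$ and
$\phi:\GG\to L$ be the projections. Let $\nu$ be the product of counting
measure and $\mu$. Put $U_M=\{1\}\times B(1,M\delta)$ and $U=U_1$. All
translates are left translates.

We use Ruzsa's covering argument in the following form. If $W$ is nonempty,
open and precompact, and $Y$ is precompact, then
\begin{equation}\label{eq:ruzsa}
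 Y\subset FWW^{-1}\quad\text{for some }F\subset Y\text{ with }
 |F|\le\nu(YW)/\nu(W).
\end{equation}
Indeed, take $F$ maximal such that the sets $fW$ are disjoint. The one
substantial external result we need is the following.

\begin{theorem}[Tao {\cite[Theorem 5.4]{Tao}}]\label{thm:bsg}
Let $A_1,A_2$ be nonempty open precompact subsets of a unimodular locally
compact group with Haar measure $\nu$. Let $M\ge2$ and suppose that
\[
 \int(1_{A_1}*1_{A_2})^2\,d\nu\ge M^{-1}\nu(A_1)^{3/2}\nu(A_2)^{3/2}.
\]
Then there are an open precompact $M^C$-approximate group $H_0$ and an element
$g$ such that $\nu(H_0)\le M^C\nu(A_1)^{1/2}\nu(A_2)^{1/2}$ and
$\nu(A_1\cap gH_0)\ge M^{-C}\nu(A_1)$. Here $C$ is absolute.
\end{theorem}

\begin{proposition}\label{prop:model}
There is an open precompact symmetric set $H\subset\GG$ containing $1$, with
$\phi(H)\subset B(1,C)$, that has the following properties for each $j\ge1$.
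\begin{enumerate}
\item[(H1)] For $1\le M\le1/\delta$, the set $H^jU_M$ is covered by
$\lesssim M^D$ translates of $H$.
\item[(H2)] For each $x\in L$, the set $\pi\bigl(H^j\cap\phi^{-1}(B(x,\delta))\bigr)$
has few elements.
\item[(H3)] For each $g\in G$, the set $\phi\bigl(H^j\cap\pi^{-1}(g)\bigr)$ is
covered by few balls of radius $\delta$.
\item[(H4)] For each fixed nonzero subalgebra $\fh\subset\fg$ and all $0<r\le c$,
\[
 \vol_\fh\{v\in\fh:|v|\le r,\ \exp v\in\phi(H)\}\gtrsim r^{\dim\fh}.
\]
\end{enumerate}
\end{proposition}

We use (H4) only for a finite list of subalgebras depending on $L$.

\begin{proof}
For $i=1,2$ let $A_i=\bigcup_{x\in X_i}\{\iota_i(x)\}\times B(x,\delta/2)$. In
\eqref{eq:triple} the pair $(x_1,x_2)$ determines $x_3$. Hence
$|X_1||X_2|\ge\delta^{-2D}/K$, and so $1/K\ll\nu(A_i)\ll1$. For a triple
satisfying \eqref{eq:triple}, the product of the pieces belonging to $x_1$ and
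$x_2$ lies in $\{\iota_3(x_3)\}\times B(x_3,C\delta)$. Thus $1_{A_1}*1_{A_2}$
has integral $\gg1/K$ over a set of measure $O(1)$. By Cauchy--Schwarz its
square has integral $\gg K^{-2}$. We claim that there is an open set
$S\subset A_1$ with
\begin{equation}\label{eq:S}
 \nu(S)\gtrsim1,\qquad \nu\bigl((S^{-1}S)^j\bigr)\lesssim1\quad(j\ge1).
\end{equation}
If $L$ is unimodular, take $S=A_1\cap gH_0$ from Theorem~\ref{thm:bsg}.

Otherwise let $x\in L$ act on $\R$ by the scalar $|\det\Ad x|^{-1}$. The group
$\GG\ltimes\R$ is unimodular, with Haar measure $d\nu(g)\,dt$ in the
coordinates $g\cdot t$. The same computation applies to the sets
$A_i\cdot(-1,1)$ and gives an open $\widetilde S\subset A_1\cdot(-1,1)$
satisfying the analogue of \eqref{eq:S}. Its projection $S\subset A_1$ has
$\nu(S)\gtrsim1$. Some fibre of $\widetilde S$ has length $\gtrsim1$, and hence
so does $\widetilde S^{-1}\widetilde S\cap\R$. Therefore every fibre of
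$(\widetilde S^{-1}\widetilde S)^{j+1}$ over $(S^{-1}S)^j$ has length
$\gtrsim1$. This proves \eqref{eq:S}.

Put $H=(S^{-1}S)^2$.

(H1). By \eqref{eq:ruzsa} with $W=S^{-1}S$, the set $H^j$ is covered by few
translates of $H$. One of the $O(\delta^{-D})$ pieces of $A_1$ meets $S$ in
measure $\gtrsim\delta^D$, so $\nu(U\cap S^{-1}S)\gtrsim\delta^D$. By
\eqref{eq:ruzsa} with $W=U\cap S^{-1}S$, the set $U$ is covered by few
translates of $H$, and hence so is $UH^j$. Finally
$H^jU_M\subset U_{CM}H^j$, and $U_{CM}$ is covered by $O(M^D)$ translates
of $U$.

(H2) and (H3). Fix $s\in S$. For $h\in H^j$, the set $hs^{-1}S$ has measure
$\gtrsim1$ and lies in $H^{j+1}$, which has measure $\lesssim1$. So a family of
elements $h\in H^j$ has few members provided that each $p\in H^{j+1}$ lies in
$O(1)$ of these sets. Note that $p\in hs^{-1}S$ implies $sh^{-1}p\in A_1$.

For (H2), take a family with $\phi(h)\in B(x,\delta)$ and with the $\pi(h)$
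distinct. The points $sh^{-1}p$ have distinct $G$-coordinates, and their
$L$-coordinates lie in a ball of radius $O(\delta)$. As $X_1$ is
$\delta$-separated, $O(1)$ of them lie in $A_1$. For (H3), take a family with
$\pi(h)=g$ and with the $\phi(h)$ $\delta$-separated. The points $sh^{-1}p$
have the same $G$-coordinate, and their $L$-coordinates are
$c\delta$-separated. As $\iota_1$ is injective, $O(1)$ of them lie in $A_1$.

(H4). The map $\phi$ is injective on $A_1$, so $\mu(\phi(S))\gtrsim1$. For
$x\in L$ put
\[
 V_x=\{v\in\fh:|v|\le r/3,\ x\exp v\in\phi(S)\}.
\]
By Fubini's theorem $\int\vol_\fh(V_x)\,d\mu(x)\gtrsim r^{\dim\fh}$, and the
integrand is supported in a fixed compact set. So
$\vol_\fh(V_x)\gtrsim r^{\dim\fh}$ for some $x$. Fix $v_0\in V_x$. The
bi-Lipschitz map $v\mapsto\log(\exp(-v_0)\exp v)$ sends $V_x$ into the set
in (H4).
\end{proof}

\section{Power maps are almost homomorphisms}\label{sec:power}

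For a subset $Z$ of a group, put
\[
 E_{k,n}(Z)=\{g_1^n\cdots g_k^n:\ g_1,\dots,g_k\in Z,\ g_1\cdots g_k=1\}.
\]
The point of the next lemma is that its bound does not depend on $n$.

\begin{lemma}\label{lem:power}
Let $Q$ be a nonempty finite symmetric subset of a group, let $Z$ be another
subset, and let $M\ge1$. Suppose that $|ZQ^4|\le M|Q|$, and that
$|\{q^{-1}gq:q\in Q\}|\le M$ for every $g\in Z\cup Q^2$. Then
$|E_{k,n}(Z)|\le M^{2k^2}$ for all $k\ge2$ and all integers $n$.
\end{lemma}

\begin{proof}
Given $y_1,\dots,y_l\in Z\cup Q^2$, the map $q\mapsto(q^{-1}y_iq)_{i\le l}$ on
$Q$ has a fibre of size at least $M^{-l}|Q|$. If $q,q_0$ lie in this fibre then
$qq_0^{-1}$ commutes with each $y_i$. So at least $M^{-l}|Q|$ elements of $Q^2$
commute with all the $y_i$.

Let $g_1\cdots g_k=1$ with $g_i\in Z$. Choose $z_1,\dots,z_{k-1}\in Q^2$ in
turn, each commuting with all the $g_i$ and with all earlier choices. There are
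at least $(M^{-(2k-2)}|Q|)^{k-1}$ ways to do this. Put $z_0=z_k=1$ and
$h_i=g_iz_{i-1}^{-1}z_i\in ZQ^4$. Different choices give different tuples
$(h_i)$, and by telescoping
\[
 h_1\cdots h_k=1,\qquad h_1^n\cdots h_k^n=g_1^n\cdots g_k^n.
\]
At most $(M|Q|)^{k-1}$ tuples of $k$ elements of $ZQ^4$ have product $1$. Hence
$|E_{k,n}(Z)|\le M^{(2k-1)(k-1)}$.
\end{proof}

When $\phi(g)$ is near the identity, write $\ell(g)=\log\phi(g)$. Define the
symmetric sets
\[
 Z_j=\{g\in H^j:|\ell(g)|\le j\sqrt\delta\},\qquad Q=\pi(Z_1).
\]
By (H4), $\mu(\phi(Z_1))\gtrsim\delta^{D/2}$, so (H3) gives
$|Q|\gtrsim\delta^{-D/2}$. By (H2), $|\pi(Z_j)|\lesssim\delta^{-D/2}$. Since
$Z_jZ_1^4\subset Z_{j+5}$, we obtain
\begin{equation}\label{eq:size}
 |\pi(Z_j)Q^4|\lesssim|Q|.
\end{equation}
If $g\in Z_j$ and $q\in Z_1$, then $g^{-1}q^{-1}gq\in H^{2j+2}$, and
$\ell(g^{-1}q^{-1}gq)=O(\delta)$ by \eqref{eq:bch}. By (H2), $\pi(g)$ has few
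conjugates under $Q$. A power of $\pi(g)$ has no more conjugates than $\pi(g)$
does, so
\begin{equation}\label{eq:conj}
 |\{q^{-1}\pi(g)^mq:q\in Q\}|\lesssim1\qquad(g\in Z_j,\ m\in\Z).
\end{equation}
As $Q^2\subset\pi(Z_3)$, Lemma~\ref{lem:power} now gives
\begin{equation}\label{eq:E}
 |E_{k,n}(\pi(Z_j))|\lesssim1\qquad\text{uniformly in }n.
\end{equation}

\section{Covering sets of powers}\label{sec:cover}

Fix an ideal $\fa$ of $\fg$ with $[\fg,\fa]\ne0$, and put $d=\dim\fa$. For
Theorem~\ref{thm:main}(b) we take $\fa=\fg$. For Theorem~\ref{thm:main}(a) we
take the term at which the lower central series of $\fg$ stabilises, so that
$[\fg,\fa]=\fa\neq0$. For $\SO(3)$ both choices give $\fa=\fg$. Put
\[
 Y(r)=\{g\in H^2:\ \ell(g)\in\fa,\ |\ell(g)|\le r\}.
\]
Call $(n,r)$ \emph{admissible} if $n$ is a positive integer, $r\ge\delta$ and
$nr\le\sqrt\delta$. For such a pair, let $T(n,r)$ be the least number of
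translates of $H$ that cover $\{g^n:g\in Y(r)\}$. This is finite and
nondecreasing in $r$. By (H1),
\begin{equation}\label{eq:two}
 T(2,r)\lesssim1.
\end{equation}
An optimal cover partitions $Y(r)$ into $T(n,r)$ Borel sets, according to the
first translate containing $g^n$. We call these sets \emph{$(n,r)$-classes}. If
$a,b$ lie in the same class, then $a^{-n}b^n\in H^2$.

\begin{lemma}[Submultiplicativity]\label{lem:submult}
If $(3mn,r)$ is admissible, then $T(mn,r)\lesssim T(m,r)\,T(n,3mr)$.
\end{lemma}

\begin{proof}
Let $P$ be an $(m,r)$-class and fix $a\in P$. For $b\in P$ put
$w_b=a^{-m}b^m\in H^2$. Then $\ell(w_b)\in\fa$ and
$\ell(w_b)=m(\ell(b)-\ell(a))+O(m^2r^2)$, so $w_b\in Y(3mr)\subset Z_2$.

Let $Z=\{1,\pi(a)^m,\pi(a)^{-m}\}\cdot\pi(Z_2)$. By \eqref{eq:size} we have
$|ZQ^4|\lesssim|Q|$. By \eqref{eq:conj}, each element of $Z$ is a product of
two elements with few conjugates under $Q$, and so has few conjugates itself.
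Lemma~\ref{lem:power} shows that $E=E_{3,n}(Z)$ has few elements.

The three factors in $b^m\cdot w_b^{-1}\cdot a^{-m}=1$ project into $Z$. Hence
$\pi(b^{mn})=\eta\,\pi(a^{mn}w_b^n)$ for some $\eta\in E$. Also
\[
 \ell(a^{mn}w_b^n)=mn\,\ell(b)+O(m^2n^2r^2)=\ell(b^{mn})+O(\delta).
\]
Therefore $b^{mn}\in(\eta,1)\,a^{mn}w_b^n\,U_C$. The elements $w_b^n$ lie in
$T(n,3mr)$ translates of $H$. By (H1), the set $\{b^{mn}:b\in P\}$ is covered
by $\lesssim T(n,3mr)$ translates of $H$. Now sum over $P$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $(n,r)$ be admissible and put $T=T(n,r)$. There are
$a,b_1,\dots,b_d\in Y(r)$, with $a^{-n}b_i^n\in H^2$ for each $i$, such that
every unit vector of $\fa$ is a linear combination of the vectors
$v_i=\ell(a^{-1}b_i)\in\fa$ with coefficients of size $\lesssim T/r$.
\end{lemma}

\begin{proof}
By (H4), some $(n,r)$-class $P$ has $\vol_\fa\ell(P)\gtrsim r^d/T$. Fix
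$a\in P$. The set $V=\ell(a^{-1}P)\subset\fa$ is a bi-Lipschitz image of
$\ell(P)$. It therefore has volume $\gtrsim r^d/T$, and it lies in the ball of
radius $3r$ about $0$. Choose $v_1,\dots,v_d\in V$ with $|\det(v_1,\dots,v_d)|$
at least half its supremum. By Cramer's rule
$V\subset\{\sum t_iv_i:|t_i|\le2\}$, so $|\det(v_1,\dots,v_d)|\gtrsim r^d/T$.
By Cramer's rule again, the coefficients of a unit vector have size at most
$(3r)^{d-1}/|\det(v_1,\dots,v_d)|\lesssim T/r$.
\end{proof}

The next lemma supplies the eventual contradiction. Taking $n$th powers
stretches conjugacy classes near the identity of $L$ by a factor $n$, but it
cannot increase the number of conjugates in $G$.

\begin{lemma}[Obstruction]\label{lem:obstruct}
There is a constant $C_0\ge1$ such that, if $(n,r)$ is admissible and
$T(n,r)\le K^{-C_0}r/\delta$, then $n\le K^{C_0}$.
\end{lemma}

\begin{proof}
Fix unit vectors $e\in\fg$ and $u\in\fa$, depending only on $L$ and $\fa$, with
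$[e,u]\neq0$. Expanding $u$ by Lemma~\ref{lem:spread}, we find $a,b\in Y(r)$
such that $w=a^{-n}b^n\in H^2$ and such that $g=a^{-1}b$ and $v=\ell(g)$
satisfy
\[
 \kappa:=|[e,v]|\gtrsim r/T(n,r).
\]
By \eqref{eq:bch}, $\ell(w)=nv+O(\delta)$.

Put $s=\delta/\kappa$. Taking $C_0$ large makes $s$ smaller than any prescribed
constant. The curve $f(t)=\exp(t\ad e)v$ has derivative $\exp(t\ad e)[e,v]$, so
\begin{equation}\label{eq:curve}
 \tfrac12\kappa|t-t'|\le|f(t)-f(t')|\le2\kappa|t-t'|\qquad(|t|,|t'|\le s).
\end{equation}
By (H4) there is a set $I\subset[-s,s]$ of measure $\gtrsim s$ such that for
each $t\in I$ some $x_t\in H$ has $\phi(x_t)=\exp(te)$. Let $a_t,b_t,g_t,w_t$
be the images of $a,b,g,w$ under $y\mapsto x_tyx_t^{-1}$. They all lie in $Z_j$
for some $j=O(1)$.

We have $\ell(g_t)=f(t)=v+O(\delta)$. By (H2), $\pi(g_t)$ takes few values as
$t$ ranges over $I$. Since $a_t^{-1}b_tg_t^{-1}=1$, we have
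\[
 \pi(w_t)\in E_{3,n}(\pi(Z_j))\,\pi(g_t)^n .
\]
By \eqref{eq:E}, $\pi(w_t)$ also takes few values. By (H3), the points
$\phi(w_t)$ are covered by few balls of radius $\delta$.

On the other hand, $\ell(w_t)=nf(t)+O(\delta)$. If $\phi(w_t)$ and
$\phi(w_{t'})$ lie in the same ball, then \eqref{eq:curve} gives
$|t-t'|\ll\delta/(n\kappa)=s/n$. So $I$ has measure $\lesssim s/n$, and
therefore $n\lesssim1$. The implied constant does not depend on $C_0$, so the
lemma holds for $C_0$ large enough.
\end{proof}

In the next lemma the old value $T(n,r)$ affects only the radius. It does not
appear in the new bound.

\begin{lemma}[Erasing the losses]\label{lem:reset}
Suppose that $[\fg,\fa]=\fa$. There is a constant $C_1$ such that, if $(n,r)$
is admissible and
\[
 \delta\le\rho\le r\,\bigl(K\,T(n,r)\bigr)^{-C_1},
\]
then $T(n,\rho)\le K^{C_1}n^D$.
\end{lemma}

\begin{proof}
Write $T=T(n,r)$. The notation $\lesssim$ hides no dependence on $T$.

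\emph{Step 1: commutators fill a dense part of a ball of radius $\rho$.}
Since $[\fg,\fa]=\fa$, we can fix unit vectors $e_i\in\fg$ and $u_i\in\fa$,
depending only on $L$ and $\fa$, such that $[e_1,u_1],\dots,[e_d,u_d]$ is a
basis of $\fa$. Expand each $u_i$ by Lemma~\ref{lem:spread} and use
multilinearity of the determinant. After relabelling, with repetitions allowed,
we obtain $a,b_1,\dots,b_d\in Y(r)$ with $a^{-n}b_i^n\in H^2$ such that
$g_i=a^{-1}b_i$ and $v_i=\ell(g_i)$ satisfy
\[
 \bigl|\det([e_1,v_1],\dots,[e_d,v_d])\bigr|\gtrsim(r/T)^d.
\]
As $\fa$ is an ideal, we may define $\Psi:[-1,1]^d\to\fa$ by
\[
 \Psi(t)=\sum_{i=1}^d\bigl(\exp(t_i\ad e_i)v_i-v_i\bigr).
\]
Its derivative $J=\Psi'(0)$ has columns $[e_i,v_i]$, each of norm $O(r)$. Hence
\[
 \Lambda:=\max(1,\,r\|J^{-1}\|)\lesssim T^d .
\]
Also $\|\Psi'(t)-J\|\ll r|t|$. Put $s=c/\Lambda$ with $c$ small. On the cube
$[-s,s]^d$ we then have $\|J^{-1}\Psi'(t)-\mathrm{Id}\|\le1/2$. So $\Psi$ is
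injective on this cube and has Jacobian at least $2^{-d}|\det J|$ there. It
maps the cube into the ellipsoid
\[
 \mathcal E=\{Jt:|t|\le2\sqrt d\,s\}.
\]
Every semi-axis of $\mathcal E$ is at least $sr/\Lambda=cr/\Lambda^2$, which is
at least $\rho$ if $C_1$ is large. Thus $\mathcal E$ is covered by
$O(|\det J|s^d\rho^{-d})$ balls of radius $\rho$ in $\fa$.

Let $I$ be the set of $t\in[-s,s]^d$ such that $\exp(t_ie_i)\in\phi(H)$ for
all $i$. By (H4) it has measure $\gtrsim s^d$, so
$\vol_\fa\Psi(I)\gtrsim|\det J|s^d$. Hence some ball $\mathcal B\subset\fa$ of
radius $\rho$ satisfies
\begin{equation}\label{eq:dense}
 \vol_\fa(\Psi(I)\cap\mathcal B)\gtrsim\rho^d.
\end{equation}
The factors that depend on $T$ have cancelled.

For each $t\in I$ with $\Psi(t)\in\mathcal B$, choose $x_i\in H$ with
$\phi(x_i)=\exp(t_ie_i)$ and put
\[
 w_t=\prod_{i=1}^d g_i^{-1}x_ig_ix_i^{-1}\in H^{10d}.
\]
Let $W$ be the set of these elements. By \eqref{eq:bch} and $r^2\le\delta$, we
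have $\ell(w_t)=\Psi(t)+O(\delta)$.

\emph{Step 2: covering $Y(\rho)$.}
By \eqref{eq:dense}, $\Psi(I)\cap\mathcal B$ contains $\gtrsim(\rho/\delta)^d$
points that are $C\delta$-separated. For $C$ large the corresponding sets
$w_tU$ are disjoint, so $\nu(WU)\gtrsim(\rho/\delta)^d\delta^D$.

The set $\ell(Y(\rho)W)$ lies within $O(\delta)$ of a ball of radius $2\rho$ in
$\fa$. So $\phi(Y(\rho)W)$ is covered by $O((\rho/\delta)^d)$ balls of radius
$\delta$, and (H2) gives $\nu(Y(\rho)WU)\lesssim(\rho/\delta)^d\delta^D$.

By \eqref{eq:ruzsa} there is a set $F\subset Y(\rho)$ with few elements such
that $Y(\rho)\subset FWU^2W^{-1}$. Thus for every $g\in Y(\rho)$ there are
$f\in F$ and $w,w'\in W$ with
\begin{equation}\label{eq:decomp}
 \pi(g)=\pi(fww'^{-1}),\qquad \ell(g)=\ell(fww'^{-1})+O(\delta).
\end{equation}

\emph{Step 3: taking $n$th powers.}
By construction $ww'^{-1}=\prod_{l=1}^{4d}p_l^{-1}q_l$, where each pair
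$(p_l,q_l)$ is the conjugate of some $(a,b_i)$ or $(b_i,a)$ by an element
of $H$. Consequently
\[
 p_l,\,q_l\in H^4,\qquad \ell(p_l),\,\ell(q_l)=O(r),\qquad
 p_l^{-n}q_l^n\in H^4 .
\]
Put $h=\prod_{l=1}^{4d}p_l^{-n}q_l^n\in H^{16d}$. The first equation in
\eqref{eq:decomp} says that
\[
 \pi\bigl(g\,q_{4d}^{-1}p_{4d}\cdots q_1^{-1}p_1\,f^{-1}\bigr)=1,
\]
and all $8d+2$ factors lie in $Z_j$ for some $j=O(1)$. So
$\pi(g^n)=\eta\,\pi(f^nh)$ for some $\eta$ in the set
$E=E_{8d+2,n}(\pi(Z_j))$, which has few elements by \eqref{eq:E}. By
\eqref{eq:bch} and the second equation in \eqref{eq:decomp},
\[
 \ell(f^nh)=n\Bigl(\ell(f)+\sum_l\bigl(\ell(q_l)-\ell(p_l)\bigr)\Bigr)+O(n^2r^2)
 =\ell(g^n)+O(n\delta).
\]
Therefore $g^n\in(\eta,1)f^nH^{16d}U_{Cn}$. There are few choices of
$(\eta,f)$, so (H1) gives $T(n,\rho)\lesssim n^D$. The implied constant does
not depend on $C_1$, so the lemma holds for $C_1$ large enough.
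\end{proof}

\section{Proofs of the upper bounds}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Suppose that $(\log K)^2\le c\log(1/\delta)$ for a small constant $c$. Put
$r=\delta^{3/4}$, and let $n$ be a power of $2$ with $K^{C_0}<n\le2K^{C_0}$.
Then $(3n,r)$ is admissible. Lemma~\ref{lem:submult} and \eqref{eq:two} give
$T(2m,r)\lesssim T(m,r)$ whenever $2m\le n$. Hence, for $c$ small,
\[
 T(n,r)\le K^{O(\log K)}\le K^{-C_0}\delta^{-1/4}=K^{-C_0}r/\delta .
\]
This contradicts Lemma~\ref{lem:obstruct}. So
$\log K\gg\sqrt{\log(1/\delta)}$. For small $\delta$ this forces $K>16$, so
$K=\delta^{-2D}/R(\delta)$ and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $n_i=2^{2^i}$, and let $i_*$ be least with $n_{i_*}>K^{C_0}$. Then
$n_{i_*}\le K^{2C_0}$ and $i_*\ll\log\log K$. Choose constants in the
following order.
\begin{itemize}
\item Take $C_2\ge C_1+2DC_0$ so large that \eqref{eq:two} gives
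$T(2,r)\le K^{C_2}$.
\item Take $C_3$ so large that the right side of Lemma~\ref{lem:submult},
including the implied factor, is at most $K^{C_3}$ whenever both covering
numbers there are at most $K^{C_2}$.
\item Put $C_4=1+2C_0+C_1(1+C_3)$.
\end{itemize}
Define $r_i=\delta^{3/4}K^{-C_4i}$.

Suppose that $\log K\cdot\log\log K\le c\log(1/\delta)$. If $c$ is small
enough, then
\[
 r_{i_*}\ge\delta^{7/8},\qquad 3n_{i_*}\le\delta^{-1/8},\qquad
 K^{C_0+C_2}\le\delta^{-1/8}.
\]
In particular, all the pairs used below are admissible. We claim that
\begin{equation}\label{eq:induct}
 T(n_i,r_i)\le K^{C_2}\qquad(0\le i\le i_*).
\end{equation}
This holds for $i=0$. Suppose it holds for some $i<i_*$, and put
$r'=r_i/(3n_i)$. Then $T(n_i,r')\le T(n_i,r_i)\le K^{C_2}$. Since
$n_{i+1}=n_i^2$, Lemma~\ref{lem:submult} gives $T(n_{i+1},r')\le K^{C_3}$. By
the choice of $C_4$ we have $r_{i+1}\le r'K^{-C_1(1+C_3)}$. So
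Lemma~\ref{lem:reset} gives
\[
 T(n_{i+1},r_{i+1})\le K^{C_1}n_{i+1}^D\le K^{C_2},
\]
which proves \eqref{eq:induct}.

It follows that $T(n_{i_*},r_{i_*})\le K^{-C_0}r_{i_*}/\delta$, although
$n_{i_*}>K^{C_0}$. This contradicts Lemma~\ref{lem:obstruct}. Hence
$\log K\cdot\log\log K\gg\log(1/\delta)$, and so
\[
 \log K\gg\frac{\log(1/\delta)}{\log\log(1/\delta)} .
\]
As before, $K=\delta^{-2D}/R(\delta)$ for small $\delta$, and the result
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:so3}]
Give $\SO(3)$ the Riemannian metric induced by the Frobenius norm. Then
$\|x-y\|\le\dist(x,y)\le2\|x-y\|$. So $X$ is $\delta$-separated for $\dist$,
and $\dist(xy,x\circ y)\le2\delta$. Apply Theorem~\ref{thm:main}(a) with
$\Omega=\SO(3)$ and $\lambda=2$, use $|X|\asymp\delta^{-3}$, and decrease $c$.
Every step, including Theorem~\ref{thm:bsg}, is effective.
\end{proof}

\section{The Heisenberg group}

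The notation of Sections \ref{sec:model}--\ref{sec:proof} is no longer in
force. On bounded subsets of $\Heis$, the metric $\dist$ is comparable to the
Euclidean metric.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
As in Behrend's construction \cite{Behrend}, we replace integers by their
vectors of digits. Let $k$ be the least positive integer with
$2^{2k-k^2}\le\delta$, and put $M=2^k$ and $N=M^k$. Then
$k\asymp\sqrt{\log(1/\delta)}$ and $M^2\le\delta N\le M^4$. For $u,v\in\Z^k$,
indexed by $0,\dots,k-1$, put
\[
 \theta(u)=\frac1N\sum_iu_iM^i,\qquad
 \beta(u,v)=\sum_{i+j\ge k}u_iv_jM^{i+j-k}.
\]
Since $\beta$ is bilinear and integer-valued, the law
\[
 (u,v,w)(u',v',w')=(u+u',\,v+v',\,w+w'+\beta(u,v'))
\]
makes $G=\Z^k\times\Z^k\times\Z$ a group. Define $\psi:G\to\Heis$ by
$\psi(u,v,w)=(\theta(u),\theta(v),w/N)$. If $0\le u_i,v_j<M$ for all $i,j$,
then $0\le\beta(u,v)\le N$ and
\begin{equation}\label{eq:digits}
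 0\le\theta(u)\theta(v)-\frac{\beta(u,v)}N
 =\frac1{N^2}\sum_{i+j<k}u_iv_jM^{i+j}\le\frac{k^2M}N .
\end{equation}
Consider the following boxes in $G$:
\begin{align*}
 P_1&=\{0\le u_i,v_i<M/2,\ \ 2N\le w\le3N\},\\
 P_2&=\{0\le u_i,v_i<M/2,\ \ 4N\le w\le5N\},\\
 P_3&=\{0\le u_i,v_i<M,\ \ 6N\le w\le9N\}.
\end{align*}
We have $P_1P_2\subset P_3$ and $|P_1||P_2|\ge N^6/M^4$. The map $\psi$ sends
the union of the boxes injectively into
$N^{-1}\Z^3\cap([0,1]^2\times[0,10])$. If $g\in P_1$ and $h\in P_2$, then
\eqref{eq:digits} gives
\[
 \dist(\psi(g)\psi(h),\psi(gh))\ll k^2M/N\le k^22^{-k}\delta,
\]
so this distance is less than $\delta/2$ when $\delta$ is small.

Colour each point $p\in N^{-1}\Z^3$ by the residue of $Np$ modulo
$q=\lceil C\delta N\rceil$. For a suitable constant $C$, each colour class is
$\delta$-separated within our region. Choose one colour class in each
$\psi(P_i)$ so as to retain a proportion at least $q^{-9}$ of the triples
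$(\psi(g),\psi(h),\psi(gh))$. The number retained is at least
$N^6M^{-O(1)}\ge\delta^{-6}e^{-O(k)}$.

The three sets $\psi(P_i)$ are at distance $\gg1$ from one another, so the
union of the chosen classes is $\delta$-separated. Extend it to a maximal
$\delta$-separated set $X$, and extend the inverse of $\psi$ on this union to
an injection of $X$ into the infinite group $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:green}]
By (i) and (iii), $\psi(A^{12})$ lies in a fixed compact set $\Omega$, and
$\psi$ respects words of length at most $12$ in elements of $A$ and their
inverses, up to an error $O(1/N)$. Put $\delta=c/N$, with $c$ so small that
points of $\Omega$ at Euclidean distance at least $1/N$ are at distance at
least $\delta$ for $\dist$.

For $x,y\in N^{-1}\Z\cap[-1,1]$, use (ii) to choose
$(x,y,z_{x,y})\in\psi(A)$. The commutator of $(1,0,*)$ and $(0,z,*)$ is
$(0,0,z)$. Hence $\psi(A^5)$ comes within $O(1/N)$ of each of the points
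\[
 (x,\,y,\,z_{x,y}+z),\qquad x,y,z\in N^{-1}\Z\cap[-1,1].
\]
These points are $1/N$-separated in the Euclidean metric. So there is
$A_1\subset A^5$ with $|A_1|\asymp N^3$ on which $\psi$ is injective with
$\delta$-separated image.

Put $M=|A^{10}|/N^3$. Partition $\R^3$ into half-open cubes of side $1/N$, and
assign each $g\in A^{10}$ to the cube containing $\psi(g)$. For a given cube
and a given $g\in A_1$, there are $O(1)$ elements $h\in A_1$ with $gh$ assigned
to that cube. So each cube accounts for $O(N^3)$ pairs in $A_1\times A_1$.

At most $N^3/C$ cubes have more than $CM$ elements assigned to them. For a
large constant $C$ these account for at most half the pairs, and we discard
them. In each remaining occupied cube, keep one assigned element with the
largest number of representations as $gh$ with $g,h\in A_1$. Then keep the best
of the eight parity classes of cubes. This gives a set $A_3\subset A^{10}$ on
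which $\psi$ is injective with $\delta$-separated image, such that $gh\in A_3$
for $\gg N^6/M$ pairs $(g,h)\in A_1\times A_1$.

Apply Theorem~\ref{thm:main}(b) with $X_1=X_2=\psi(A_1)$, $X_3=\psi(A_3)$ and
$\lambda=O(1)$, taking the $\iota_i$ to be the corresponding inverses of
$\psi$. For large $N$ we obtain $M\ge\exp(c\sqrt{\log N})$. Since
$|A^{10}|\le K^9|A|$, the corollary follows.
\end{proof}

\end{document}
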